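\documentclass[11pt, reqno, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vi}{\mathbf{i}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vF}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\intd}{\,\mathrm{d}}
\DeclareMathOperator{\Sp}{Sp}
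\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Quasi-polynomial bounds for sums of binary forms]{Quasi-polynomial density bounds\\ for sums of binary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be a binary form of degree $k\ge2$, and let $c_1,\dots,c_s$ be non-zero integers with sum zero, where $s\ge\max\{k^2+k+1,6k+5\}$. We show that a subset of $[X]^2$ in which every solution of $\sum c_i\Phi(\vx_i)=0$ is collinear has density at most $\exp(-(\log X)^{1/12-o(1)})$. Given local solubility and enough variables, the same holds for the system formed by $\Phi$ and all its derivatives. Both results follow from a quasi-polynomial lower bound for the number of solutions in a dense set. The exponent $1/12$ cannot be raised beyond $1/2$.
\end{abstract}
\maketitle

\section{Introduction}

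A subset of $[X]=\{1,\dots,X\}$ with no non-trivial solution to a given translation-invariant linear equation has density $O(\exp(-(\log X)^{c}))$; see Schoen and Sisask \cite{SS} and Kelley and Meka \cite{KM}. Behrend's construction \cite{Beh} shows that in general only the value of $c$ can be improved. For systems of higher degree the known bounds are much weaker. Prendiville \cite{Pre} treated sums of binary forms and saved a power of $\log\log X$. Parsell, Prendiville and Wooley \cite{PPW} reduced the number of variables required, and Henriot \cite{Hen} saved a power of $\log X$. Here we obtain bounds of Behrend's shape.

We keep the terminology of \cite{Pre}. Given a binary form $\Phi\in\Z[x,y]$ of degree $k$, let $\vF=(F_1,\dots,F_N)$ be a maximal linearly independent family of non-constant partial derivatives of $\Phi$, including $\Phi$ itself. Put $K=\sum_l\deg F_l$.

\begin{definition}
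A tuple of points of $\Z^2$ is \emph{diagonal} if its members are collinear. A tuple $\vc=(c_1,\dots,c_s)$ of non-zero integers is \emph{non-singular} if the system
\begin{equation}\label{system}
c_1\vF(\vx_1)+\dots+c_s\vF(\vx_s)=0
\end{equation}
has a solution with Jacobian of rank $N$ over $\R$ and over each $\Q_p$.
\end{definition}

Our result for a single equation needs no local hypothesis.

\begin{theorem}\label{single}
Let $\Phi\in\Z[x,y]$ be a binary form of degree $k\ge2$, and let $c_1,\dots,c_s$ be non-zero integers with sum zero, where $s\ge\max\{k^2+k+1,\,6k+5\}$. If $X\ge3$ and $A\subset[X]^2$ contains only diagonal solutions to
\begin{equation}\label{equation}
c_1\Phi(\vx_1)+\dots+c_s\Phi(\vx_s)=0,
\end{equation}
then
\begin{equation}\label{bound}
|A|\ll X^2\exp\Bigl(-c\Bigl(\frac{\log X}{\log\log X}\Bigr)^{1/12}\Bigr).
\end{equation}
Here $c>0$ and the implicit constant depend only on $\Phi$ and $\vc$.
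\end{theorem}

In \cite{Pre} the bound is $X^2(\log\log X)^{-1/(s-1)}$, for non-singular $\vc$ and $s\ge(\frac34+o(1))k^3\log k$. It is deduced from the corresponding statement for the whole system \eqref{system}, namely \cite[Theorem 5.1]{Pre}. We strengthen that statement too.

\begin{theorem}\label{full}
Let $\Phi\in\Z[x,y]$ be a binary form of degree $k\ge2$, and let $\vc$ be non-singular with $c_1+\dots+c_s=0$. Suppose that
\begin{equation}\label{range}
s>\min\bigl\{2N(k+1),\ \tfrac13k(k+1)(k+2)\bigr\}\quad\text{and}\quad s\ge k(N+5)+5.
\end{equation}
If $A\subset[X]^2$ contains only diagonal solutions to \eqref{system}, then \eqref{bound} holds.
\end{theorem}

\begin{remark}
The range \eqref{range} contains the range $s\ge kN(\log K+\log\log K+27)$ of \cite{Pre}. Suppose that $k\ge3$ and that $\Phi$ is not a multiple of a power of a linear form. Then $N\ge2k-1$ by \cite[\S2]{Pre}, so \eqref{range} also contains the range $s>2N(k+1)$ of \cite{PPW}.
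\end{remark}

The strongest earlier bound we know of in either setting is Henriot's $X^2(\log X)^{-c}$, with $c$ depending on $\Phi$ and $\vc$. We do not determine the best exponent in \eqref{bound}, but Proposition \ref{lower} shows that it is at most $1/2$ in both theorems.

Both theorems come from a counting result in any dimension. From now on $\vF=(F_1,\dots,F_N)$ denotes any tuple of linearly independent forms in $\Z[x_1,\dots,x_d]$, of positive degrees $k_1,\dots,k_N$. We put $k=\max k_l$ and $K=\sum k_l$, and assume that $k\ge 2$. We call $\vF$ \emph{translation-dilation invariant} if the span of $1,F_1,\dots,F_N$ is closed under translations. Let $R(A)$ count the solutions of \eqref{system} in $A^s$, and let $J_t(X)$ count the solutions of $\sum_{i\le t}(\vF(\vx_i)-\vF(\vy_i))=0$ with $\vx_i,\vy_i\in[X]^d$.

\begin{theorem}\label{count}
Let $t\in\N$ be such that $J_t(X)\le X^{2td-K+o(1)}$. Let $c_1,\dots,c_s$ be non-zero integers with sum zero, where $s\ge\max\{2t+1,\,k(N+5)+5\}$. Suppose that either
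\begin{enumerate}[\upshape(A)]
\item $\vF$ is translation-dilation invariant and $\vc$ is non-singular, or
\item $N=1$.
\end{enumerate}
Then there is $C=C(\vF,\vc)$ such that every $A\subset[X]^d$ of density $\delta>0$ satisfies
\[
R(A)\ge\exp\bigl(-C\log^{12}(3/\delta)\log\log(3/\delta)\bigr)X^{sd-K}.
\]
\end{theorem}

Henriot \cite[\S1]{Hen}, following a question of Magyar, asks for a density increment argument giving $\gg_\delta X^{sd-K}$ solutions. Theorem \ref{count} provides one. Chow, Prendiville and Vazquez \cite{CPV} use arithmetic regularity to obtain a count of the right order for a linear equation paired with an equation in $k$th powers. For single equations in dimension one, translation invariance was first dispensed with by Browning and Prendiville \cite{BP}.

The arguments of \cite{Pre,PPW,Hen} replace $X$ by a small power of $X$ at each density increment. We instead work on polynomial Bohr sets, and pass to subprogressions only to remove rational relations between the phases. The main step, Proposition \ref{restriction}, is a restriction estimate which loses no power of the density when $A$ has no density increment. To prove it we show that, for any measure on the $\eta$-large spectrum of $A$, a proportion $\eta^{O(k)}$ of the mass is almost annihilated by a Bohr set of small rank. We prove this for dense subsets of $\Z^N$ in \S\ref{spectrum}, using the sifting argument of \cite{KM} and the recent almost-periodicity argument of Hosseini, Kelley and Lovett \cite{HKL}. A Weyl-type estimate then transfers it to the sparse set $\vF(A)$.

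\subsection{Notation}
In \S\S\ref{weyl}--\ref{counting} we assume the hypotheses of Theorem \ref{count}, and implicit constants depend at most on $\vF$ and $\vc$. Let $u$ be the least even integer exceeding $k(N+1)$, so that
\begin{equation}\label{s and u}
s\ge u+4k+3.
\end{equation}
Fix $k'$ with $k<k'<k+\frac1{32}$ and $k'(N+1)<u$.

We write $|\cdot|$ for the supremum norm of a vector, and $\|\cdot\|$ for its distance in this norm to the integer lattice. For $f:\Z^N\to\R$ put $\hat f(\alpha)=\sum_nf(n)e(\alpha\cdot n)$, where $e(y)=e^{2\pi iy}$. Measures on $\Z^N$ are regarded as functions. Norms and convolutions on $\Z^N$ use counting measure, and $\oint$ denotes integration over $\T^N=\R^N/\Z^N$.

\section{Weyl-type estimates}\label{weyl}

We need the standard estimates of the circle method, uniformly over long subprogressions.

\begin{definition}
A \emph{grid} of side $Y$ is a set $\G=\vr+q\cdot[Y]^d\subset[X]^d$ with $q\in\N$. In case (A) put $\vF_\G=\vF$ and $B_l=Y^{k_l}$. In case (B) let $\vF_\G(\vy)=\sum b_\vi\vy^\vi$ be $\vF(\vr+q\vy)-\vF(\vr)$ divided by the greatest common divisor of its coefficients. Put $B_1=\max_\vi|b_\vi|Y^{\deg\vi}$, where $\deg\vi=i_1+\dots+i_d$. In both cases let $B=B_1\cdots B_N$.
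\end{definition}

Then $B\ll X^K$, and for some $T\in GL_N(\Q)$ we have
\begin{equation}\label{rescale}
\vF(\vr+q\vy)=\vF(\vr)+T\,\vF_\G(\vy).
\end{equation}
Moreover
\begin{equation}\label{lipschitz}
|F_{\G,l}(\vy)-F_{\G,l}(\vy')|\ll B_l|\vy-\vy'|/Y\qquad(\vy,\vy'\in[Y]^d).
\end{equation}
Define the \emph{height} of $\alpha\in\T^N$ by
\[
H(\alpha)=\min_{q\in\N}\max\{q,\ B_1\|q\alpha_1\|,\dots,B_N\|q\alpha_N\|\}.
\]
For a non-zero integer $a$ we have
\begin{equation}\label{height}
H(\alpha\pm\alpha')\le2H(\alpha)H(\alpha'),\qquad |a|^{-1}H(\alpha)\le H(a\alpha)\le|a|H(\alpha).
\end{equation}
The set $\{H\le Q\}$ has measure $O(Q^{N+1}/B)$, and therefore
\begin{equation}\label{height integral}
\oint H^{-u/k'}\ll1/B.
\end{equation}

\begin{lemma}\label{circle}
There are constants $\vartheta,\iota>0$ such that the following holds, with $\vartheta_1=\vartheta/(20kN)$. Let $X$ be large, let $\G$ be a grid of side $Y\ge X^{1-\iota}$, and let $\nu$ be the law of $\vF_\G(\vy)$ for $\vy$ uniform in $[Y]^d$. Then
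\begin{enumerate}[\upshape(i)]
\item $|\hat\nu(\alpha)|\ll H(\alpha)^{-1/k'}+Y^{-\vartheta}$;
\item $\oint|\hat\nu|^{2t}\ll Y^{\vartheta_1/4}/B$ and $\oint|\hat\nu|^{s-1/2}\ll1/B$;
\item $\oint\hat\nu(c_1\alpha)\cdots\hat\nu(c_s\alpha)\intd\alpha\gg1/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a real polynomial $P=\sum_{1\le\deg\vi\le k}\alpha_\vi\vy^\vi$, let $H(P)$ be the minimum over $q\in\N$ of $\max_\vi\{q,Y^{\deg\vi}\|q\alpha_\vi\|\}$. Take the least $q$ attaining it, and write $P=P_1/q+P_2$, where the coefficients of $P_1$ are the integers nearest to the $q\alpha_\vi$. These integers and $q$ are jointly coprime. Splitting into residue classes gives
\begin{equation}\label{major}
\E_{\vy\in[Y]^d}\,e(P(\vy))=\E_{\vy\in[q]^d}\,e\Bigl(\frac{P_1(\vy)}q\Bigr)\int_{[0,1]^d}e(P_2(Y\vy))\intd\vy+O\Bigl(\frac{H(P)}Y\Bigr).
\end{equation}
By \cite[Chapters 1 and 2]{ACK}, the average on the right is $O(q^{-1/k'})$. The integral is $O((1+\lambda)^{-1/k'})$, where $\lambda$ is the largest modulus of a coefficient of $P_2(Y\vy)$. By \cite[Theorem 1.3]{PPW}, if $\vartheta$ is small and the left side has modulus at least $Y^{-\vartheta}$, then $H(P)\le Y^{1/2}$. In that event the left side is therefore $O(H(P)^{-1/k'})$.

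To prove (i) it now suffices to show that $H(\alpha)\ll H(P)$ when $P=\alpha\cdot\vF_\G$ and $H(P)\le Y^{1/2}$. In case (A), linear independence shows that a fixed non-zero integer multiple of $\alpha_l$ is a fixed integer combination of the coefficients of $P$ of degree $k_l$. This is enough.

In case (B), some coefficient $b$ of $\vF_\G$ of degree $k$ satisfies $1\le|b|\ll(X/Y)^k$. Hence $q\alpha=a/b+\beta$ with $a\in\Z$ and $|\beta|\le H(P)Y^{-k}$. For every $\vi$ we have $b_\vi\ll X^k/Y$. So, if $\iota$ is small, both $\|q\alpha b_\vi\|$ and $|\beta b_\vi|$ are less than $1/(2|b|)$. It follows that $b\mid ab_\vi$ for all $\vi$, whence $b\mid a$. Thus $|\beta b_\vi|=\|q\alpha b_\vi\|\le H(P)Y^{-\deg\vi}$, and $B_1\|q\alpha\|\le H(P)$. This proves (i).

By \eqref{rescale} we have $\oint|\hat\nu|^{2t}\le Y^{-2td}J_t(X)$, which gives the first part of (ii) for small $\iota$. As $s\ge2t+1$, the region where $|\hat\nu|\ll Y^{-\vartheta}$ then contributes $O(1/B)$ to the second integral. Elsewhere we use (i) and \eqref{height integral}.

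By (i), (ii) and H\"older's inequality, the region $H>Q$ contributes $O((Q^{-1/k'}+Y^{-\vartheta})^{1/2}/B)$ to the integral in (iii). Let $Q$ tend slowly to infinity and apply \eqref{major} on the remaining region. The integral becomes $(\mathfrak J\prod_p\sigma_p+o(1))/B$, uniformly in $\G$. Here $\mathfrak J$ is the singular integral over $[0,1]^{sd}$ formed with the polynomials $F_{\G,l}(Y\vy)/B_l$, and $\sigma_p$ is the $p$-adic density formed with $\vF_\G$. The bounds quoted from \cite{ACK} show that these converge absolutely and uniformly, and that $\sigma_p=1+O(p^{-2})$. Each factor is positive if there is a non-singular solution in $(0,1)^{sd}$ or $\Z_p^{sd}$ respectively, by the inverse function theorem or Hensel's lemma; see \cite[\S4]{Pre}.

In case (A) the factors do not depend on $\G$, and translating and dilating the given local solutions shows that they are positive. In case (B), consider any non-constant polynomial over $\R$ or $\Z_p$. If its gradient is non-zero at $\vy$, then $(\vy,\dots,\vy)$ is a non-singular solution. Thus $\mathfrak J$ is a positive continuous function on the compact set of real coefficient vectors of norm one. Likewise $\sigma_p$ is a positive continuous function on the compact set of primitive coefficient vectors over $\Z_p$. Each is therefore bounded below independently of $\G$, and (iii) follows.
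\end{proof}

\section{The large spectrum of a dense set}\label{spectrum}

In this section $B_1,\dots,B_N\ge1$ are arbitrary, all constants are absolute, and $L$ is sufficiently large. We use smooth substitutes for Bohr sets.

\begin{definition}
For a finite list $\Gamma$ of vectors in $\R^N$ put $\rk\Gamma=|\Gamma|+N$ and
\[
\|n\|_\Gamma=\max\Bigl\{\max_l|n_l|/B_l,\ \max_{\gamma\in\Gamma}\|\gamma\cdot n\|\Bigr\}\qquad(n\in\Z^N).
\]
For $0<\rho\le1$, the \emph{Bohr measure} $\beta_{\Gamma,\rho}$ is the probability measure on $\Z^N$ proportional to $\exp(-\|n\|_\Gamma/\rho)$. We also put
\[
\Sp(\Gamma,\rho)=\{\alpha\in\T^N:\|\alpha\cdot n\|\le\|n\|_\Gamma/\rho\text{ for all }n\in\Z^N\}.
\]
\end{definition}

\begin{lemma}\label{bohr}
Let $\beta=\beta_{\Gamma,\rho}$ and $r=\rk\Gamma$, and let $z$ have law $\beta$.
\begin{enumerate}[\upshape(i)]
\item $\beta(n+y)\le e^{\|y\|_\Gamma/\rho}\beta(n)$, and $\|\beta\|_\infty\le(6/\rho)^r/B$.
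\item $\E\,e^{\theta\|z\|_\Gamma/\rho}\le16^{\theta r}$ for $0\le\theta\le\frac12$, and $\E\|z\|_\Gamma\le3r\rho$.
\item If $|\hat\beta(\alpha)|\ge\lambda>0$, then $\alpha\in\Sp(\Gamma,\lambda\rho)$.
\item If $\alpha\in\Sp(\Gamma,\rho_1)$, then $\E|1-e(\alpha\cdot z)|\le20r\rho/\rho_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S(y)$ count the $n$ with $\|n\|_\Gamma\le y$. Covering by cubes in $\R^N\times\T^{|\Gamma|}$ and taking differences, we find that $S(2y)\le4^rS(y)$ and $S(\rho)\ge(\rho/2)^rB$. The second bound and the triangle inequality give (i). Since $\sum_ne^{-\|n\|_\Gamma/\rho}=\int_0^\infty S(\rho y)e^{-y}\intd y$, the first bound gives (ii) for $\theta=\frac12$. The rest of (ii) follows from Jensen's inequality, and implies (iv). For (iii), note that
\[
4\lambda\|\alpha\cdot y\|\le\|\beta(\cdot+y)-\beta\|_1\le2(1-e^{-\|y\|_\Gamma/\rho}).\qedhere
\]
\end{proof}

The next lemma adapts the argument of \cite[\S3]{HKL} to Bohr measures. That argument builds on Croot and Sisask \cite{CS}, Sanders \cite{San} and Lee \cite{Lee}. Fei \cite{Fei} independently obtained the same cubic rank. The third paragraph of the proof is a local form of Chang's lemma \cite{Cha}.

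\begin{lemma}\label{periodic}
Suppose that $\rk\Gamma\le L^7$. Let $z,z'$ be independent, with a common law $a\le e^L\beta_{\Gamma,\rho}$, and suppose that $\PP(z-z'\in\mathcal E)\ge\frac9{10}$. Then there are $\Gamma'\supset\Gamma$, $\rho'$ and $y$ with
\[
|\Gamma'|\le|\Gamma|+O(L^3),\qquad\rho L^{-O(1)}\le\rho'\le\rho,\qquad\beta_{\Gamma',\rho'}(\mathcal E-y)\ge\tfrac12.
\]
\end{lemma}

\begin{proof}
Write $\beta=\beta_{\Gamma,\rho}$ and $h(n)=\PP(n-z\in\mathcal E)$, and put $\lambda=20L$ and $\epsilon=10^{-4}$. By Jensen's inequality, $\mathcal Z=\sum\beta e^{\lambda h}\ge e^{0.9\lambda-L}$. Let $f=(\beta e^{\lambda h}/\mathcal Z)^{1/2}$. The probability measure $f^2$ gives mass at most $e^{-L}$ to $\{h\le0.8\}$, so $\sum f^2h\ge\frac34$.

Let $J=\lceil\lambda^2/\epsilon^2\rceil$. For $\vz\in(\Z^N)^J$ put $h_\vz(n)=J^{-1}\sum_j1_{\mathcal E}(n-z_j)$ and $f_\vz=(\beta e^{\lambda h_\vz}/\mathcal Z)^{1/2}$. If $\vz$ has law $a^{\otimes J}$, then $\Delta=\lambda(h_\vz(n)-h(n))$ has mean zero. Hoeffding's lemma gives
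\[
\E(e^{\Delta/2}-1)^2\le\E\,e^\Delta-1\le e^{\lambda^2/(8J)}-1\le\epsilon^2/4.
\]
Call $\vz$ \emph{good} if $\|f_\vz-f\|_2\le\epsilon$. The good tuples have $a^{\otimes J}$-measure at least $\frac34$, and hence $\beta^{\otimes J}$-measure at least $\frac34e^{-LJ}$. Put $I=\lceil20LJ\rceil$ and $\rho_0=\epsilon\rho/(6IJ\rk\Gamma)$, and let $\sigma$ be the $I$-fold convolution of $\beta_0=\beta_{\Gamma,\rho_0}$. At least half the mass of $\sigma$ lies in $\{\|y\|_\Gamma\le\epsilon\rho/J\}$. Averaging over $\vz$ with law $\beta^{\otimes J}$ and using Lemma \ref{bohr}(i), we find $\vz$ for which
\[
T=\{y:\|y\|_\Gamma\le\epsilon\rho/J,\ \vz+(y,\dots,y)\text{ is good}\}
\]
has $\sigma(T)\ge\frac14e^{-LJ}$. For $y\in T$, the ratio of $f_\vz(n)$ to $f_{\vz+(y,\dots,y)}(n+y)$ lies between $e^{-\epsilon}$ and $e^{\epsilon}$, so $\|f_\vz-f(\cdot+y)\|_2\le3\epsilon$. Let $\sigma_T$ be $\sigma$ conditioned on $T$. The $\sigma_T$-average of $f(\cdot+y)$ has norm at least $1-6\epsilon$. By Parseval's identity, $|\hat f|^2$ therefore has mass at most $16\epsilon$ outside $\mathcal S=\{|\hat\sigma_T|\ge\frac12\}$.

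Call $\Lambda\subset\mathcal S$ \emph{independent} if $|\hat\beta_0|\le\frac13$ at every non-trivial combination of its elements with coefficients $0,\pm1$. Suppose that such a set has size $I$. Choose unimodular $\zeta_\gamma$ with $\zeta_\gamma\hat\sigma_T(\gamma)\ge\frac12$, and let $p(y)=\prod_{\gamma\in\Lambda}(1+\frac14\re\zeta_\gamma e(\gamma\cdot y))$. Expanding gives $\sum\sigma p\le2$. Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac14$, we obtain the contradiction
\[
I/16\le\sum\sigma_T\log p\le\log\sum\sigma_Tp\le LJ+\log8.
\]
Hence there is a maximal independent set $\Lambda$, of size less than $I$. Put $\Gamma'=\Gamma\cup\Lambda$. Maximality and Lemma \ref{bohr}(iii) show that $\mathcal S\subset\Sp(\Gamma',\rho_0/(2I))$.

Let $\rho'=\epsilon\rho_0/(40I\rk\Gamma')$, and let $y$ have law $\beta_{\Gamma',\rho'}$. By Parseval's identity and Lemma \ref{bohr}(iv), $\E\|f(\cdot-y)-f\|_2^2\le66\epsilon$. Consequently
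\[
\E\sum_nf(n)^2h(n+y)\ge\tfrac34-2\sqrt{66\epsilon}>\tfrac12.
\]
The left side is an average of the $\beta_{\Gamma',\rho'}$-measures of translates of $\mathcal E$.
\end{proof}

We combine this with sifting \cite{KM,BS}. What matters in the next lemma is that the mass captured does not depend on $L$, while the rank does not depend on $\eta$.

\begin{lemma}\label{concentration}
Let $\omega$ be a probability measure on $\T^N$, and put $\phi(n)=\int e(\alpha\cdot n)\intd\omega(\alpha)$. Let $\rk\Gamma\le L^6$ and $\eta\ge e^{-L}$. Suppose that some translate of $\{|\phi|\ge\eta\}$ has $\beta_{\Gamma,\rho}$-measure at least $e^{-L}$. Then there are $\Gamma'\supset\Gamma$ and $\rho'$ with
\[
|\Gamma'|\le|\Gamma|+O(L^4),\qquad\rho'\ge\rho L^{-O(L)},\qquad\omega(\Sp(\Gamma',\rho'))\gg\eta^4.
\]
\end{lemma}

\begin{proof}
For some $\zeta\in\{\pm1,\pm i\}$, a translate $G$ of $\{\re\zeta\phi\ge\eta/2\}$ has measure at least $e^{-L}/4$. If $g\ge0$ is summable and supported on any translate of $G$, then
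\begin{equation}\label{positive}
\sum_{z,z'}g(z)g(z')\phi(z-z')=\int|\hat g|^2\intd\omega\ge\Bigl(\int|\hat g|\intd\omega\Bigr)^2\ge\frac{\eta^2}4\|g\|_1^2.
\end{equation}

Call $(\Gamma',\rho')$ a \emph{successor} of $(\Gamma,\rho)$ if $\Gamma'\supset\Gamma$ and the first two conclusions of Lemma \ref{periodic} hold with $3L$ in place of $L$. Pass to a successor whenever this doubles $\sup_y\beta_{\Gamma,\rho}(G-y)$. The process stops after $O(L)$ steps. Rename the final pair $(\Gamma,\rho)$ and write $\beta=\beta_{\Gamma,\rho}$. After translating $G$, we have $\theta=\beta(G)\ge e^{-L}/8$, and
\begin{equation}\label{successor}
\beta_{\Gamma',\rho'}(G-y)\le4\theta\quad\text{for all successors $(\Gamma',\rho')$ and all $y$.}
\end{equation}

Let $\sigma=\beta_{\Gamma,\rho/(6\rk\Gamma)}$, and let $\sigma'\le2\sigma$ be $\sigma$ conditioned on $\|z\|_\Gamma\le\rho$. Take independent variables $z,z'$ with law $\sigma'$ and $n,n'$ with law $\beta$. Put
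\[
P(z,z')=\PP_n(n+z\in G,\ n+z'\in G),\qquad S^2=\E\,P(z,z')^2.
\]
Then $S\ge\E P=\E_n\,\sigma'(G-n)^2\ge\theta^2/e^2$. Applying \eqref{positive} to $g=\sigma'1_{G-n}$ and averaging over $n$ gives
\begin{equation}\label{correlation}
\E\,P(z,z')\phi(z-z')\gg\eta^2\theta^2.
\end{equation}

We claim that $S\ll\theta^2$. With $G'=(G-n)\cap(G-n')$, we have
\[
\E\,1_{G'}(z)1_{G'}(z')\bigl(1-10\cdot1_{P(z,z')<S/5}\bigr)=\E\,P^2\bigl(1-10\cdot1_{P<S/5}\bigr)\ge S^2/2.
\]
Fix $n,n'$ for which the average over $z,z'$ is at least $S^2/2$, and let $a$ be $\sigma'$ conditioned on $G'$. Then $\sigma'(G')\ge S/2$, so $a\le e^{3L}\sigma$. Two independent samples $z,z'$ from $a$ satisfy $P(z,z')\ge S/5$ with probability at least $\frac9{10}$. In that event $P(z-z',0)\ge S/(5e)$, by Lemma \ref{bohr}(i). Lemma \ref{periodic} now provides a successor $(\Gamma',\rho')$ and a point $y$ such that
\[
\frac S{10e}\le\sum_m\beta_{\Gamma',\rho'}(m)P(y+m,0)=\sum_{m\in G}\beta(m)\beta_{\Gamma',\rho'}(G-m-y).
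\]
By \eqref{successor} this is at most $4\theta^2$, which proves the claim.

From \eqref{correlation} and the Cauchy--Schwarz inequality we deduce that
\[
\eta^4\ll\sum_{z,z'}\sigma(z)\sigma(z')|\phi(z-z')|^2=\iint|\hat\sigma(\alpha-\alpha')|^2\intd\omega(\alpha)\intd\omega(\alpha').
\]
So for some $\alpha'$ we have $|\hat\sigma(\alpha-\alpha')|\gg\eta^2$ on a set of $\alpha$ of $\omega$-measure $\gg\eta^4$. Take $\Gamma'=\Gamma\cup\{\alpha'\}$ and apply Lemma \ref{bohr}(iii).
\end{proof}

\section{An extremal weight}\label{extremal}

We now begin the proof of Theorem \ref{count}. Let $C_1$ be a large constant and $\eps$ a small one, both depending only on $\vF$ and $\vc$. Implicit constants do not depend on $\eps$ unless this is indicated. Put $L=\log(2/\delta)+L_0$, where $L_0$ is sufficiently large in terms of all these data. Set
\[
\rho_h=L^{-C_1hL},\qquad h_0=\lceil3L/\eps\rceil,\qquad D_*=C_1(h_0+1)L^4,\qquad M=1/\rho_{h_0+1},
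\]
\[
E=M^{3D_*},\qquad\tau=E^{-10},\qquad Q=E^{10ks},\qquad Q_1=Q^{10k(N+3)},\qquad Z=Q_1^5.
\]
Then $D_*\le L^6$ and $Z\le e^{L^8}$, and
\begin{equation}\label{cost}
D_*\log Z\ll_\eps L^{12}\log L.
\end{equation}
If $X$ is at most a fixed power of $Z^{D_*}$, then the theorem follows from $R(A)\ge1$. We may therefore assume that every $Y\ge XZ^{-D_*}$ satisfies $Y\ge X^{1-\iota}$ and $Y^{\vartheta_1}\ge Z^{D_*}$.

\begin{definition}
A \emph{structure of level $h$} consists of the following data.
\begin{enumerate}[(i)]
\item A subspace $V\subset\R^D$, where $0\le D\le C_1hL^4$, defined by linear equations with integer coefficients of modulus at most $M$.
\item A grid $\G=\vr+q\cdot[Y]^d$ with $Y\ge XZ^{-\codim V}$.
\item A real $D\times N$ matrix $\Theta$ with columns in $V$, and a function $W:[Y]^d\to(0,1]$ such that, for all $\vx,\vx'$,
\begin{equation}\label{weight}
|\log W(\vx)-\log W(\vx')|\le\rho_h^{-1}\|\Theta(\vF_\G(\vx)-\vF_\G(\vx'))\|+\tau\codim V.
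\end{equation}
\end{enumerate}
With averages taken over $\vx\in[Y]^d$, its \emph{score} is
\[
\frac{\E\,1_A(\vr+q\vx)W(\vx)}{\E\,W(\vx)+\tau}+\tau\codim V.
\]
\end{definition}

Let $\delta_h$ be the supremum of the scores at level $h$. Then $e^{-L}\le\delta_0\le\dots\le\delta_{h_0+1}\le2$, so there is $h\le h_0$ with
\begin{equation}\label{stable}
\delta_{h+1}\le(1+\eps)\delta_h.
\end{equation}
Fix this $h$, and fix a structure of level $h$ with score exceeding $\delta_h-\tau/4$. Heights and Bohr measures are from now on formed with the numbers $B_l$ of its grid. Put $g(\vx)=1_A(\vr+q\vx)/\delta_h$, so that $0\le g\le e^L$.

The second term of the score forces $\Theta$ to be irrational in $V$. The argument is the abelian case of the factorisation step of Green and Tao \cite{GT}.

\begin{lemma}\label{irrational}
If $m\in\Z^D\setminus V^\perp$ is a row vector with $|m|\le M$, then $H(m\Theta)>Q_1$.
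\end{lemma}

\begin{proof}
Suppose not. Then $q_0m\Theta=a+\beta$ with $q_0\le Q_1$, $a\in\Z^N$ and $|\beta_l|\le Q_1/B_l$. By Cramer's rule there is $v\in V\cap\Z^D$ with $|v|\le(DM)^D\le E$ and $m\cdot v\ne0$. The matrix
\[
\Theta'=\Theta-\frac{v\,(a+\beta)}{q_0\,m\cdot v}
\]
has columns in $V'=V\cap m^\perp$. Partition $[Y]^d$ into grids of common difference $q_0|m\cdot v|\le Q_1^2$ and side $\lceil Y/Z\rceil$, leaving a remainder of proportion $O(Q_1^2/Z)\le\tau^2/4$. If $\vx,\vx'$ lie in one of these grids, then $a$ makes an integral contribution to $(\Theta-\Theta')(\vF_\G(\vx)-\vF_\G(\vx'))$. By \eqref{lipschitz}, the contribution of $\beta$ is $O(EQ_1^3/Z)\le\tau\rho_h$.

In view of \eqref{rescale}, the restriction of $W$ to each of these grids therefore gives a structure of level $h$ with subspace $V'$. By averaging, on one of them the first term of the score falls by at most $\tau/4$. The second term rises by $\tau$. The new score exceeds $\delta_h$, which is a contradiction.
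\end{proof}

We next replace $W$ by weights adapted to the coefficients $c_i$. As in Bourgain's work \cite{Bou99}, we use two widths and a common centre. For $0<\rho\le1$, Poisson summation gives
\[
\psi_\rho(y):=\sum_{l\in\Z}\operatorname{sech}(\pi(y+l)/\rho)=\rho\sum_{l\in\Z}\operatorname{sech}(\pi\rho l)e(ly),
\]
and $1\le\psi_\rho(0)\le2$. On $\T^D$ let $\chi(\theta)=\prod_j\psi_\rho(\theta_j)/\psi_\rho(0)$. This function is even, with values in $(0,1]$. Its Fourier coefficients are positive with sum one, and $\hat\chi(0)\ge(\rho/2)^D$. Moreover
\begin{equation}\label{chi lipschitz}
|\log\chi(\theta)-\log\chi(\theta')|\le\pi D\|\theta-\theta'\|/\rho,
\end{equation}
\begin{equation}\label{chi tails}
\chi(\theta)\le e^{-L^8}\ \text{ if }\|\theta\|>L^8\rho,\qquad\sum_{|m|>L^8/\rho}\hat\chi(m)\le e^{-L^8}.
\end{equation}
Let $\chi_1=\chi_2$ be this function for $\rho=\rho_hL^{-20}$, and let $\chi_3=\dots=\chi_s$ be this function for $\rho=\rho_hL^{-40}$. Put $\langle\chi_i\rangle=\sum_{m\in V^\perp}\hat\chi_i(m)$, so that $\langle\chi_i\rangle\ge E^{-1}$.

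Let $\Theta_0=\Theta/(c_1\cdots c_s)$, and let $\Gamma$ be the list of its rows. Given a centre $\vx_0\in[Y]^d$, define
\[
n_i(\vx)=c_i(\vF_\G(\vx)-\vF_\G(\vx_0)),\qquad U_i(\vx)=\chi_i(\Theta_0n_i(\vx))/\langle\chi_i\rangle.
\]
For $f:[Y]^d\to\R$ let $f\nu_i$ denote the function $n\mapsto\E_\vx f(\vx)1_{n_i(\vx)=n}$. Put
\[
\nu_i=1\nu_i,\qquad w_i=U_i\nu_i,\qquad\mu_i=(gU_i)\nu_i.
\]
By \eqref{height}, parts (i) and (ii) of Lemma \ref{circle} hold for each $\nu_i$.

\begin{lemma}\label{equidistribution}
For every centre and every $i$, the following hold.
\begin{enumerate}[\upshape(i)]
\item If $H(\alpha)\le Q$, then $\hat w_i(\alpha)=\hat\nu_i(\alpha)+O(Q^{-N-2})$.
\item For every $\alpha$ there is $\xi\in\Sp(\Gamma,\rho_hL^{-54})$ with $|\hat w_i(\alpha)|\ll H(\alpha+\xi)^{-1/k'}+Q^{-N-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{expansion}
\hat w_i(\alpha)=\langle\chi_i\rangle^{-1}\sum_m\hat\chi_i(m)\hat\nu_i(\alpha+m\Theta_0).
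\end{equation}
By \eqref{chi tails}, the terms with $|m|>M_0=L^{48}/\rho_h$ are negligible. Note that $2M_0\le M$. The terms with $m\in V^\perp$ sum to $\hat\nu_i(\alpha)$. If $H(\alpha)\le Q$, then all remaining terms have $H(\alpha+m\Theta_0)\gg Q_1/Q$, by Lemma \ref{irrational} and \eqref{height}. So (i) follows from Lemma \ref{circle}(i).

For (ii), choose $\xi=m_0\Theta_0$ with $|m_0|\le M_0$ so as to minimise $H(\alpha+\xi)$. If $|m|\le M_0$ and $m\notin m_0+V^\perp$, then $H(\alpha+m\Theta_0)^2\gg Q_1$ for the same reason. Finally, $\sum_{m\in m_0+V^\perp}\hat\chi_i(m)$ is a Fourier coefficient of the restriction of $\chi_i$ to the torus $V/(V\cap\Z^D)$. It is therefore at most the mean $\langle\chi_i\rangle$ of that restriction.
\end{proof}

Put $\rho_*=L\rho_{h+1}$. Call a list $\Gamma'\supset\Gamma$ \emph{admissible} if $\rk\Gamma'\le D+C_1L^4$, and in that case call $\beta_{\Gamma',\rho_*}$ a \emph{fine} measure. A fine measure is bounded by $E/B$.

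Suppose that $\Gamma'$ is admissible and that $\Psi:\Z^N\to(0,\infty)$ satisfies $|\log\Psi(n)-\log\Psi(n')|\le2\|n-n'\|_{\Gamma'}/\rho_*$. Then $\Psi\circ n_i$, divided by its maximum, is the weight of a structure of level $h+1$ on $\G$. For the rows of its matrix we take $\Gamma'$ together with the vectors $\mathbf e_l/(CB_l)$, where the $\mathbf e_l$ are the standard basis vectors and $C$ is large in terms of \eqref{lipschitz}. For its subspace we take the product of $V$ with the space of the new coordinates. Hence \eqref{stable} gives
\begin{equation}\label{no increment}
\E\,g(\vx)\Psi(n_i(\vx))\le(1+\eps)\,\E\,\Psi(n_i(\vx))+2\tau\max_\vx\Psi(n_i(\vx)).
\end{equation}

For fine $\kappa$, apply this with $\Psi(n)=\kappa(y-n)$ and with $\Psi(n)=\chi_i(\Theta_0n)\kappa(y-n)$. Since $\max_\vx\kappa(y-n_i(\vx))\ll(E/B)\exp(-\max_l|y_l|/B_l)$, we obtain
\begin{equation}\label{smoothed}
(g\nu_i)*\kappa\le(1+\eps)\,\nu_i*\kappa+\mathfrak e,\qquad\mu_i*\kappa\le(1+\eps)\,w_i*\kappa+E\mathfrak e,
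\end{equation}
where $\mathfrak e\ge0$ and $\|\mathfrak e\|_1\ll\tau E$.

\begin{lemma}\label{centre}
The centre can be chosen so that, for every $i$, we have $\|\mu_i\|_1=1+O(\eps)$ and $\|\hat\mu_i-\hat w_i\|_\infty\ll\eps$.
\end{lemma}

\begin{proof}
For every centre, $\|w_i\|_1=1+O(1/Q)$ by Lemma \ref{equidistribution}(i). Hence $\|\mu_i\|_1\le1+2\eps$ by \eqref{no increment}. By \eqref{chi tails} and \eqref{weight}, either $U_i(\vx)\le Ee^{-L^8}$ or $W(\vx_0)\ge(1-\eps/2)W(\vx)$. As $U_i(\vx)$ is symmetric in $\vx$ and $\vx_0$, it follows that $\E_{\vx_0}W(\vx_0)U_i(\vx)\ge(1-\eps)W(\vx)$. By our choice of structure,
\[
\E_{\vx_0}W(\vx_0)\|\mu_i\|_1\ge(1-\eps)\,\E\,gW\ge(1-2\eps)\,\E\,W.
\]
So some centre has $\sum_i\|\mu_i\|_1\ge s(1-2\eps)$, and the first claim follows.

For $|\zeta|=1$, apply \eqref{no increment} with $\Psi(n)=\chi_i(\Theta_0n)(2+\re\zeta e(\alpha\cdot n))$. Together with the first claim, this gives $\re\zeta(\hat\mu_i(\alpha)-\hat w_i(\alpha))\le O(\eps)$.
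\end{proof}

Fix this centre. For the first two variables we need uniformity in a different sense. Let $j\in\{1,2\}$, and let $\kappa$ be a Bohr measure. Take $\vx$ uniform in $[Y]^d$ and, independently, $z$ with law $\kappa$. Put $y=n_j(\vx)+z$. For $f:[Y]^d\to\R$ define
\[
\|f\|_{j,\kappa}^2=\E\,\bigl|\E(f(\vx)\mid y)\bigr|^2=\sum_{n}\frac{((f\nu_j)*\kappa)(n)^2}{(\nu_j*\kappa)(n)}.
\]
This is at most $\E f^2$.

\begin{lemma}\label{wide}
If $j\in\{1,2\}$ and $\kappa$ is fine, then $\|(g-1)U_j^{1/2}\|_{j,\kappa}^2\ll\eps$.
\end{lemma}

\begin{proof}
Let $b=(\chi_j(\Theta_0y)/\langle\chi_j\rangle)^{1/2}$ and $\varsigma=\exp(\pi DL^{20}\|z\|_{\Gamma}/\rho_h)-1$. By \eqref{chi lipschitz},
\[
|b^a-U_j(\vx)^{a/2}|\le\varsigma\,U_j(\vx)^{a/2}\qquad(a=1,2).
\]
The variable $\varsigma$ is independent of $\vx$. As $C_1$ is large, Lemma \ref{bohr}(ii) gives $\E\varsigma^2\le e^{-4L}$. Hence $\E\,b^2$ and $\E\,gb^2$ are both $1+O(\eps)$, and $\E(g-1)^2(b-U_j^{1/2})^2\ll e^{-2L}$. It thus suffices to bound $\E\,b^2(\bar g-1)^2$, where $\bar g=\E(g\mid y)$. By \eqref{smoothed},
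\[
\E\,b^2\bar g^2\le(1+\eps)\,\E\,b^2\bar g+O(e^L\tau E^2).
\]
Since $\E\,b^2\bar g=\E\,gb^2$, expanding the square completes the proof.
\end{proof}

\section{The counting theorem}\label{counting}

Until the end of the proof of Proposition \ref{restriction}, fix $j\in\{1,2\}$ and $i\ge3$, and let $\mu$ be either $\mu_i$ or $w_i$. Then $\|\mu\|_1\le2$ and $\mu\le e^Lw_i\le E^2\nu_i$.

We first transfer Lemma \ref{concentration} to $\mu$. The opening step is the familiar lower bound for the additive energy of a large spectrum, as in \cite{Blo}. For $p=2$ it is the starting point of Bourgain's restriction argument \cite{Bou89}.

\begin{lemma}\label{transfer}
Let $Y^{-\vartheta_1}\le\eta\le1$, and let $\omega$ be a probability measure on $\{|\hat\mu|\ge\eta\}$.
\begin{enumerate}[\upshape(i)]
\item If $\eta\ge e^{-(u+2)L}$, then $\omega\{|\hat\kappa|\ge\frac12\}\gg\eta^{4k+1/4}$ for some fine measure $\kappa$.
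\item If $\eta<e^{-(u+2)L}$, then $\omega\{|\hat\kappa|\ge\frac12\}\gg\eta^{4k-1}$ for some Bohr measure $\kappa$ with $\|\kappa\|_\infty\le Y^\vartheta/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be even, and let $\xi=\alpha_1-\alpha_2+\dots-\alpha_p$, where the $\alpha_r$ are independent with law $\omega$. Choose unimodular $\zeta(\alpha)$ with $\zeta\hat\mu=|\hat\mu|$, and put $\psi(n)=\int\zeta(\alpha)e(\alpha\cdot n)\intd\omega$. By H\"older's inequality,
\[
\eta^p\le\Bigl(\sum\mu|\psi|\Bigr)^p\le2^pe^L\sum w_i|\psi|^p\le2^pe^L\,\E|\hat w_i(\xi)|.
\]
Thus $\E|\hat w_i(\xi)|\ge\lambda$, where $\lambda=e^{-L}(\eta/2)^p$.

Suppose that $\lambda\ge1/Q$, and let $T=C\lambda^{-k'}$ with $C$ large. For $q\le T$, let $\mathcal A_q$ be the event that $\xi$ lies in
\[
\Sp(\Gamma,\rho_hL^{-54})+q^{-1}\Z^N+\prod_l[-T/B_l,T/B_l].
\]
Lemma \ref{equidistribution}(ii) gives $\lambda\ll\sum_{q\le T}q^{-1/k'}\PP(\mathcal A_q)$. Hence $\PP(\mathcal A_q)\gg\lambda T^{1/k'-1}\gg\lambda^{k'}$ for some $q$. With $\Gamma_1=\Gamma\cup\{\mathbf e_1/q,\dots,\mathbf e_N/q\}$, we conclude that
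\begin{equation}\label{energy}
\PP(\xi\in\Sp(\Gamma_1,\varrho))\gg\lambda^{k'}\quad\text{for some }\varrho\gg\rho_hL^{-54}\lambda^{k'}.
\end{equation}

For (i), take the least even $p$ with $(\eta/2)^{p/32}\le e^{-k'L}$. Then $p\ll L$ and
\[
\lambda^{k'}\ge(\eta/2)^{p(k+1/16)}\ge e^{-O(L)},
\]
so \eqref{energy} applies. Let $z,z'$ be independent with law $\beta=\beta_{\Gamma_1,\varrho/(40\rk\Gamma_1)}$, and let $\phi$ be as in Lemma \ref{concentration}. By Lemma \ref{bohr}(iv),
\[
\E|\phi(z-z')|^p=\E|\hat\beta(\xi)|^2\gg\lambda^{k'}.
\]
The left side is therefore at least $2\eta_1^p$ for some $\eta_1\gg\eta^{k+1/16}$. As $|\phi|\le1$, we have $|\phi(z-z')|\ge\eta_1$ with probability at least $\eta_1^p\ge e^{-O(L)}$. Apply Lemma \ref{concentration} with $O(L)$ in place of $L$. It gives $\omega(\Sp(\Gamma',\rho'))\gg\eta^{4k+1/4}$, where $\rk\Gamma'\le D+O(L^4)$ and $\rho'\ge\rho_hL^{-O(L)}$. These constants do not depend on $C_1$. If $C_1$ is large enough, then $\kappa=\beta_{\Gamma',\rho_*}$ is fine and $|\hat\kappa|\ge\frac12$ on $\Sp(\Gamma',\rho')$.

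For (ii), take $p=2$, so that $\lambda\ge\eta^3$. Suppose first that $\eta\ge Q^{-1/3}$. Fix a suitable value of $\alpha_2$ in \eqref{energy}, and put $\Gamma'=\Gamma_1\cup\{\alpha_2\}$. Then $\omega(\Sp(\Gamma',\varrho/2))\gg\eta^{3k'}\ge\eta^{4k-1}$. We take $\kappa=\beta_{\Gamma',\varrho/(80\rk\Gamma')}$, which is bounded by $Z^{D_*}/B\le Y^\vartheta/B$.

If $\eta<Q^{-1/3}$, we repeat this argument with the majorant $E^2\nu_i$ in place of $e^Lw_i$, and with Lemma \ref{circle}(i) in place of Lemma \ref{equidistribution}(ii). Now $\lambda=E^{-2}\eta^2/4\ge\eta^3\ge Y^{-\vartheta/2}$, the list $\Gamma$ is replaced by the empty list, and $\varrho\gg\lambda^{k'}$. So $\rk\Gamma'=2N+1$, and $B\|\kappa\|_\infty\ll\eta^{-3k'(2N+1)}\le Y^{\vartheta/2}$.
\end{proof}

\begin{lemma}\label{schur}
Let $\kappa$ be a Bohr measure with $\|\kappa\|_\infty\le Y^\vartheta/B$, and let $0\le\mu'\le w_i*\kappa$. Then every $f:[Y]^d\to\R$ satisfies
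\[
\oint|\widehat{f\nu_j}|^2|\hat\kappa|^2|\widehat{\mu'}|^u\ll\|f\|_{j,\kappa}^2/B.
\]
\end{lemma}

\begin{proof}
Put $\varphi=(f\nu_j)*\kappa$ and $v=\nu_j*\kappa$. As $u$ is even, $|\widehat{\mu'}|^u$ is the transform of an even function $\Pi\ge0$, a convolution of copies of $\mu'$ and its reflection. By the AM--GM inequality, the integral is
\[
\sum_{n,n'}\varphi(n)\varphi(n')\Pi(n-n')\le\sum_n\frac{\varphi(n)^2}{v(n)}(v*\Pi)(n).
\]
Replacing $\mu'$ by its majorant increases $\Pi$ pointwise. So it suffices to show that
\[
\oint|\hat\nu_j||\hat w_i|^u|\hat\kappa|^2\ll1/B.
\]

Where $H\le Q$, Lemma \ref{equidistribution}(i) gives $|\hat w_i|\ll H^{-1/k'}$, and we use \eqref{height integral}. Elsewhere $|\hat\nu_j|\ll Q^{-1/k'}\le E^{-u}$. By \eqref{expansion}, convexity and Lemma \ref{circle}(i),
\[
\oint|\hat w_i|^u|\hat\kappa|^2\ll E^u\Bigl(\oint H^{-u/k'}+Y^{-\vartheta}\|\kappa\|_2^2\Bigr)\ll E^u/B.\qedhere
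\]
\end{proof}

\begin{proposition}\label{restriction}
If $f:[Y]^d\to[-E,E]$, then
\[
B\oint|\widehat{f\nu_j}|^2|\hat\mu|^{s-5/2}\ll\sup_{\kappa\text{ fine}}\|f\|_{j,\kappa}^2+e^{-2L}\,\E f^2+E^{-1}.
\]
\end{proposition}

\begin{proof}
Denote the right side by $\Xi$. Counting solutions shows that $\|\widehat{f\nu_j}\|_{2t}\le E\|\hat\nu_j\|_{2t}$ and $\|\hat\mu\|_{2t}\le E^2\|\hat\nu_i\|_{2t}$. Also $s-\frac52\ge(2t-2)+\frac12$. By H\"older's inequality and Lemma \ref{circle}(ii), the region $|\hat\mu|\le2Y^{-\vartheta_1}$ therefore contributes $O(E^{4t}Y^{-\vartheta_1/4})=O(E^{-1})$ to the left side.

For each power of two $\eta\in[Y^{-\vartheta_1},1]$, put
\[
\Omega_\eta=\int_{\eta<|\hat\mu|\le2\eta}|\widehat{f\nu_j}|^2|\hat\mu|^u.
\]
By \eqref{s and u} we have $s-\frac52-u\ge4k+\frac12$. So it suffices to prove that $B\Omega_\eta\ll\eta^{-4k-1/4}\Xi$. We may assume that $\Omega_\eta>0$. Normalise its integrand to a probability measure $\omega$, and let $\kappa$ be given by Lemma \ref{transfer}. Then
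\begin{equation}\label{level}
\Omega_\eta\cdot\omega\{|\hat\kappa|\ge\tfrac12\}\ll\oint|\widehat{f\nu_j}|^2|\hat\kappa|^2|\widehat{\mu*\kappa}|^u.
\end{equation}

If $\eta<e^{-(u+2)L}$, apply Lemma \ref{schur} with $\mu'=e^{-L}\mu*\kappa$. This gives
\[
B\Omega_\eta\ll\eta^{1-4k}e^{uL}\,\E f^2\le\eta^{-4k}e^{-2L}\,\E f^2.
\]
Otherwise $\kappa$ is fine. By \eqref{smoothed} we can write $\mu*\kappa=2\mu'+\mathfrak e'$, where $0\le\mu'\le w_i*\kappa$ and $\|\mathfrak e'\|_1\ll\tau E^2$. By Lemma \ref{schur}, the right side of \eqref{level} is
\[
\ll\|f\|_{j,\kappa}^2/B+\tau E^4\|\kappa\|_2^2\ll\Xi/B.
\]
Lemma \ref{transfer}(i) now gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Write $\Lambda(\varphi_1,\dots,\varphi_s)=(\varphi_1*\dots*\varphi_s)(0)$. H\"older's inequality gives
\begin{equation}\label{holder}
B|\Lambda(\varphi_1,\dots,\varphi_s)|\le\prod_{j=1}^2\prod_{i=3}^s\Bigl(B\oint|\hat\varphi_j|^2|\hat\varphi_i|^{s-2}\Bigr)^{1/(2s-4)}.
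\end{equation}
We compare
\begin{align*}
\Lambda_A&=\Lambda\bigl((gU_1^{1/2})\nu_1,\,(gU_2^{1/2})\nu_2,\,\mu_3,\dots,\mu_s\bigr),\\
\Lambda_0&=\Lambda\bigl(U_1^{1/2}\nu_1,\,U_2^{1/2}\nu_2,\,w_3,\dots,w_s\bigr)
\end{align*}
by changing one argument at a time.

The functions $U_j^{1/2}$, $gU_j^{1/2}$ and $(g-1)U_j^{1/2}$ are bounded by $E$ and have mean square $O(e^L)$. By Lemma \ref{wide}, the right side in Proposition \ref{restriction} is $O(1)$ for each of them, and $O(\eps)$ for the last. By Lemma \ref{centre},
\[
|\hat\mu_i-\hat w_i|^{s-2}\ll\eps^{1/2}\bigl(|\hat\mu_i|^{s-5/2}+|\hat w_i|^{s-5/2}\bigr).
\]
Thus, for each of the $s$ differences, every bracket in \eqref{holder} is $O(1)$ and at least one is $O(\eps^{1/2})$. Hence
\begin{equation}\label{comparison}
|\Lambda_A-\Lambda_0|\ll\eps^{1/(4s)}/B.
\end{equation}

It remains to bound $\Lambda_0$ from below. By Lemma \ref{circle}, $\Lambda(\nu_1,\dots,\nu_s)\asymp1/B$. Consider a solution of $\sum n_i(\vx_i)=0$. If $\|\Theta_0n_i(\vx_i)\|\le\rho_hL^{-32}$ for all $i\ge3$, then $U_2(\vx_2)\ge U_1(\vx_1)/4$, by \eqref{chi lipschitz} and the evenness of $\chi_1$. If not, then $U_i(\vx_i)\le Ee^{-L^8}$ for some $i\ge3$, by \eqref{chi tails}. Therefore
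\[
\Lambda_0\ge\tfrac12\Lambda(w_1,\nu_2,w_3,\dots,w_s)-O(E^se^{-L^8}/B).
\]

Write $\Lambda(w_1,\nu_2,w_3,\dots,w_s)-\Lambda(\nu_1,\dots,\nu_s)$ as an integral over $\T^N$. By Lemma \ref{equidistribution}(i), the region $H\le Q$ contributes $O(1/(QB))$. Elsewhere $|\hat\nu_2|^{1/2}\ll Q^{-1/(2k')}$. By \eqref{expansion}, H\"older's inequality and Lemma \ref{circle}(ii), that region contributes $O(E^sQ^{-1/(2k')}/B)=O(1/(EB))$. It follows that $\Lambda_0\gg1/B$, with a constant independent of $\eps$. Taking $\eps$ small in \eqref{comparison}, we obtain $\Lambda_A\gg1/B$.

By \eqref{rescale} and the hypothesis $\sum c_i=0$, the quantity $Y^{sd}\Lambda_A$ counts solutions of \eqref{system} in $A\cap\G$, each with weight at most $E^{2s}$. So
\[
R(A)\gg E^{-2s}Y^{sd}/B\gg E^{-2s}Z^{-sdD_*}X^{sd-K},
\]
and the theorem follows from \eqref{cost}.
\end{proof}

\section{Density bounds for solution-free sets}

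We return to binary forms, so that $d=2$.

\begin{proof}[Proof of Theorems \ref{single} and \ref{full}]
We first check the mean value hypothesis of Theorem \ref{count}.

For Theorem \ref{single} we use case (B), with $\vF=(\Phi)$, $K=k$ and $2t=k(k+1)$. After a unimodular substitution, which enlarges the box by a bounded factor, we may assume that $x^k$ occurs in $\Phi$. By H\"older's inequality, $J_t(X)$ is at most $O(X^{2t})$ times the maximum over $y$ of the number of solutions of
\[
\sum_{i\le t}\bigl(\Phi(x_i,y)-\Phi(x_i',y)\bigr)=0\qquad(x_i,x_i'\ll X).
\]
The sums $\sum_i(x_i^l-x_i'^{\,l})$ with $l<k$ can be chosen in $O(X^{k(k-1)/2})$ ways, and they determine the sum with $l=k$. By Vinogradov's mean value theorem in the sharp form of \cite{BDG}, each choice gives at most $X^{2t-k(k+1)/2+o(1)}$ solutions. Hence $J_t(X)\le X^{4t-k+o(1)}$.

For Theorem \ref{full} we use case (A). The bound $J_t(X)\le X^{4t-K+o(1)}$ holds for $t=N(k+1)$ by \cite[Theorem 2.1]{PPW}. (If $\Phi$ is a multiple of a power of a linear form, apply that theorem in one variable.) It also holds for $2t=K_2$, where $K_2=\frac13k(k+1)(k+2)$. Indeed, the system of all binary monomials of degrees $1,\dots,k$ has total degree $K_2$, and Guo and Zhang \cite{GZ} show that its mean value at this $t$ is at most $X^{4t-K_2+o(1)}$. Extend $\vF$ to a homogeneous integral basis for the span of these monomials, and sum over the $O(X^{K_2-K})$ values of the added equations.

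In both settings Theorem \ref{count} now applies, and $s\ge K+5$. There are $O(X^4)$ lines meeting $[X]^2$ in at least two points, and each contains at most $X$ points of $[X]^2$. So there are $O(X^{s+4})$ diagonal tuples. If $A$ has density $\delta>0$ and contains only diagonal solutions, then
\[
\exp\bigl(-C\log^{12}(3/\delta)\log\log(3/\delta)\bigr)\ll X^{K+4-s}\le X^{-1}.
\]
This gives \eqref{bound}.
\end{proof}

Finally we show that the exponent in \eqref{bound} cannot exceed $1/2$.

\begin{proposition}\label{lower}
Let $k\ge2$ and $s\ge3$, and take $\Phi=x^{k-1}y$ and $\vc=(1,\dots,1,1-s)$. For large $X$ there is a set $A\subset[X]^2$ with $|A|\ge X^2\exp(-O(\sqrt{\log X}))$ in which every solution of \eqref{equation} has $\vx_1=\dots=\vx_s$. When $k=2$, the tuple $\vc$ is non-singular for $\Phi$.
\end{proposition}

\begin{proof}
Behrend's construction \cite{Beh} gives a set $S\subset[X^k]$ of density $\exp(-O(\sqrt{\log X}))$ in which $\sum c_iz_i=0$ has only constant solutions. The form $\Phi$ is injective on the set of pairs of primes $x<y\le X$, which has $\gg X^2/\log^2X$ elements. Let $A$ consist of those pairs for which $\Phi(x,y)\in S+z$. Every solution in $A$ is constant, and averaging over $|z|\le X^k$ gives a set of the stated size.

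When $k=2$, the points $(1,0),(-1,0),(0,0),\dots,(0,0)$ form a rational solution of \eqref{system} at which the Jacobian has rank three.
\end{proof}

\end{document}
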